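\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\complex}{{\mathbb C}}
\newcommand{\rat}{{\mathbb Q}}
\newcommand{\Ran}{\reals_{\rm an}}
\newcommand{\Ranexp}{\reals_{\rm an,exp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\sub}{\subseteq}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof }}

\title[Every smooth function is an o-minimal integral]{A question of
Br\"ocker and an equation of Euler;\\ Every smooth function is an
o-minimal integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the divergent series of Hrushovski and Peterzil's
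counterexample to transfer in order to show that integration with
parameters does not preserve o-minimality. This answers a question
attributed to Br\"ocker. We then construct one polynomially bounded
o-minimal expansion of the real field in which every smooth function
on a cube is the integral of a smooth definable function, against any
prescribed probability measure of infinite support.
\end{abstract}

\maketitle

An expansion of the real field is {\em o-minimal} if each of its
definable subsets of $\reals$ has finitely many connected components.
It is {\em polynomially bounded} if each definable function of one
variable is eventually bounded by a power of $x$. Throughout,
``definable'' allows parameters, ``smooth'' means $C^\infty$, and
$\complex$ is identified with $\reals^2$.

Derivatives, limits and suprema of definable functions are definable.
Integrals need not be, as the logarithm already shows. But the
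logarithm is definable in a larger o-minimal structure, and it is an
old problem whether enlarging the structure always suffices. In
\cite{BF} the problem is called Br\"ocker's question. In the
terminology of Kaiser \cite{K}, it asks whether Lebesgue measure is
tame for every o-minimal structure. Its simplest form is this:
\vspace{3mm}

\noindent(*)\hspace{3mm}{\em Let $f(x,t)$ be a bounded function,
definable in an o-minimal expansion $\CM$ of the real field. Is
$$x\mapsto\int_0^1f(x,t)\,dt$$
definable in some o-minimal expansion of $\CM$?}
\vspace{3mm}

\noindent{\em Remark } After adding a constant to $f$, the integral is
the area of a plane set which depends definably on $x$. For subsets of
the line there is no difficulty, since length is definable in families
by cell decomposition.
\vspace{2mm}

The answer is known to be positive in several important cases:

1. For antiderivatives of definable functions of one variable, and
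arbitrary $\CM$. These lie in Speissegger's Pfaffian closure of $\CM$
(\cite{S}). In particular, $\la\CM,\exp\ra$ is always o-minimal.

2. For $\Ran$, the real field with restricted analytic functions. Here
the integrals are definable in $\Ranexp$, by Lion and Rolin
(\cite{LiR}) and Comte, Lion and Rolin (\cite{CLR}). Cluckers and
Miller (\cite{CM}) showed that the integration may be repeated.

3. For the expansion of $\Ran$ by the powers with real algebraic
exponents (see \cite{K}).

A positive answer in general would extend the finiteness theorems of
o-minimality to volumes and averages. A form of it is taken as a
hypothesis in part of the study of o-minimal de Rham cohomology in
\cite{BF}. A negative answer requires a way of hiding an oscillation
from every first order formula while leaving it visible to an
integral.

We take the equation for our first example from Hrushovski and Peterzil \cite{HP}. They
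consider Euler's equation and its formal solution,
\begin{equation}\label{euler}
F(z)=z^2F'(z)+z,\qquad p(z)=\sum_{n\geq1}(n-1)!\,z^n.
\end{equation}
In the o-minimal structure of Lipshitz and Robinson \cite{LR} on
Puiseux series, $p$ defines a solution on a disc. Over the reals no
such solution exists, because complex analysis would force $p$ to
converge. So formal series can be enough to guarantee o-minimality,
while classical analysis imposes further constraints. A similar gap appears
without leaving the real numbers. When the o-minimality of a structure
is guaranteed by Taylor series alone, its functions may be changed by
flat terms, and an integral detects the change.

Applied to (\ref{euler}) itself, this gives an explicit negative
answer to (*) in a polynomially bounded expansion of $\Ran$
(Theorem~\ref{explicit}). Applied to generic series it gives our main
result, Theorem~\ref{main}: in a suitable o-minimal structure, {\em
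every} smooth function on a cube occurs as an integral in (*). The two
proofs are independent of each other.
\vspace{3mm}

For the explicit example, o-minimality
is given by a theorem of Rolin, Sanz and Sch\"afke \cite{RSS}. We
state the case of Poincar\'e rank one. (Polynomial boundedness comes
with the method of \cite{RSW}, on which their proof rests.)

\begin{theorem}\label{rss}
Let $x^2y'=A(x,y)$ be a system of $r$ equations, with $A$ real
analytic near $0\in\reals^{1+r}$ and $A(0,0)=0$. Assume that the $r$
eigenvalues of $\partial A/\partial y(0,0)$ are nonzero and have
distinct arguments, and that the formal solution
$\widehat H\in x\reals[[x]]^r$ has a nonzero Stokes multiplier in the
direction of each eigenvalue. If $H:(0,\varepsilon]\to\reals^r$ is any
solution with asymptotic expansion $\widehat H$, then
$\la\Ran,H\ra$ is o-minimal and polynomially bounded.
\end{theorem}

It is already shown in \cite{RSS} that two solutions of one system may
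generate structures with no common o-minimal expansion. We will
arrange that one solution is definable and another is an integral of a
definable function. For $z\in\complex\setminus[0,\infty)$ let
$$E(z)=\int_0^\infty\frac{z\,e^{-t}}{1-zt}\,dt$$
be the Borel sum of $p$, and put $E(0)=0$. Let $S$ be the sector
$$S=\{z:\ 0<|z|<1/2,\ \ \pi/6<\arg z<11\pi/6\}.$$
With $\kappa=\sqrt3-i$ and $\lambda=1-i$ we define, for $0<x\leq1$,
$$v(x)=E(x/\kappa),\qquad w(x)=E(x/\lambda)+e^{-\lambda/x}.$$

\begin{fact}\label{borel}
\begin{enumerate}
\item $E$ is a holomorphic solution of (\ref{euler}) on
$\complex\setminus[0,\infty)$. For $\pi/6\leq\arg z\leq11\pi/6$ we have
$|E(z)|\leq2|z|$, and $E$ has asymptotic expansion $p$ there.
\item The structure $\CN=\la\Ran,v,w\ra$ is o-minimal and polynomially
bounded.
\item The restriction of $E$ to the boundary $\partial S$ is definable
in $\CN$.
\end{enumerate}
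\end{fact}
\pf (1) We have
$z^2\frac{\partial}{\partial z}\frac{z}{1-zt}=
\frac{\partial}{\partial t}\frac{z}{1-zt}$, so integration by parts
gives $z^2E'=E-z$. In the stated range of arguments $|1-zt|\geq1/2$ for
all $t\geq0$. Hence, for every $N\geq0$,
$$\Big|E(z)-\sum_{n=1}^N(n-1)!\,z^n\Big|=
\Big|\int_0^\infty\frac{z^{N+1}t^Ne^{-t}}{1-zt}\,dt\Big|
\leq2\,N!\,|z|^{N+1}.$$

(2) By (1), $x^2v'=\kappa v-x$ and $x^2w'=\lambda w-x$. Since
$|e^{-\lambda/x}|=e^{-1/x}$, the pair $(v,w)$ is asymptotic to the
formal solution $(p(x/\kappa),p(x/\lambda))$. Real and imaginary parts
give a real system of four equations. Its eigenvalues
$\kappa,\bar\kappa,\lambda,\bar\lambda$ have arguments $\mp\pi/6$,
$\mp\pi/4$. Over $\complex$ it splits into the equations
$x^2y'=\alpha y-x$, one for each eigenvalue $\alpha$. The formal
solution $p(x/\alpha)$ has Borel transform $1/(\alpha-\xi)$, so its
Borel sums on the two sides of the direction of $\alpha$ differ by
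$\pm2\pi i\,e^{-\alpha/x}\neq0$. Thus Theorem~\ref{rss} applies. On
$[\varepsilon,1]$ both functions are definable in $\Ran$.

(3) The boundary consists of $0$, the segments $\{x/\kappa\}$ and
$\{x/\bar\kappa\}$ with $0<x\leq1$, and a closed circular arc. On the
segments $E$ equals $v(x)$ and $\overline{v(x)}$, and near the arc it
is analytic.\qed

\begin{theorem}\label{explicit}
There is a bounded function $f$ on $(0,1/2]\times[0,1]$, definable in
$\CN$, such that
$$\int_0^1f(x,t)\,dt=e^{-1/x}\sin(1/x).$$
This integral is not definable in any o-minimal expansion of the real
field.
\end{theorem}
\pf Let $\gamma:[0,1]\to\partial S$ be a positively oriented
semialgebraic parametrization of class $C^1$ (its derivative vanishes
at the corners). Put
$$f(x,t)=\im\Big(w(x)-\frac1{2\pi i}\,
\frac{E(\gamma(t))\,\gamma'(t)}{\gamma(t)-x/\lambda}\Big).$$
This is definable by Fact~\ref{borel}(3). The point $z=x/\lambda$ has
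argument $\pi/4$ and modulus at most $1/\sqrt8$. So it lies in $S$, and
$|\zeta|\leq4|\zeta-z|$ for all $\zeta\in\partial S$. By
Fact~\ref{borel}(1), $f$ is bounded and $E$ is continuous on the
closure of $S$. Cauchy's formula now gives
$$\int_0^1f(x,t)\,dt=\im\big(w(x)-E(x/\lambda)\big)
=\im e^{-\lambda/x}=e^{-1/x}\sin(1/x).$$
The zero set of this function is infinite and discrete.\qed
\vspace{2mm}

\noindent{\em Remark } If the exponential is allowed then $v$ is not
needed. Substituting $u=e^{-t}$ in the definition of $E$, we find
$$\int_0^1\Big(\im w(x)-\frac{x}{1+(1+x\log u)^2}\Big)du
=e^{-1/x}\sin(1/x),$$
with an integrand definable in the o-minimal structure
$\la\Ranexp,w\ra$. Note also that $\im E$ solves a Dirichlet problem on
the semialgebraic domain $S$ with boundary values definable in $\CN$,
and is definable in no o-minimal expansion of $\CN$. For positive
results with semianalytic data, see \cite{KD}.
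\vspace{3mm}

Euler's equation leaves room for only one flat term, up to a constant
factor. To have room for all smooth functions we give up the
differential equation, and use the general criterion of Rolin,
Speissegger and Wilkie (\cite[\S\S3--5]{RSW}):

\begin{theorem}\label{rsw}
Suppose that for every $n$ and every open $U\sub\reals^n$ we are given
an algebra $\CQ(U)$ of smooth real functions on $U$, containing the
polynomials. Assume that $\CQ$ is closed under restriction,
composition and partial derivatives, and that:
\begin{enumerate}
\item If $f$ is in $\CQ$, and $y$ is a smooth function with
$f(x,y(x))=0$ and $\frac{\partial f}{\partial y}(x,y(x))\neq0$
throughout its domain, then $y$ is in $\CQ$.
\item If $f\in\CQ(U)$ vanishes on $U\cap\{x_i=c\}$, then
$f/(x_i-c)\in\CQ(U)$.
\item If $f\in\CQ(U)$ has zero Taylor series at a point, then it
vanishes near that point.
\end{enumerate}
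Then the expansion of the real field by the restrictions of the
functions of $\CQ$ to compact boxes in their domains is o-minimal and
polynomially bounded.
\end{theorem}

For a finite list $c$ of real numbers and a field $K\sub\reals$, let
$\delta_K(c)$ be the length of $c$ minus the transcendence degree of
$K(c)$ over $K$. This number does not increase when we pass to a
sublist, and
\begin{equation}\label{defect}
\delta_\rat(c)\leq\delta_K(c)\leq\delta_\rat(c)+
\operatorname{trdeg}_\rat K.
\end{equation}
Let $u=(u_1,\ldots,u_k)$ be a tuple of real formal power series, each
in its own number of variables. Write $c_m(u)$ for the list of all
their coefficients of degree at most $m$. We call $u$ {\em free} if
$\delta_\rat(c_m(u))$ is bounded independently of $m$. A family of
smooth functions $F_i:\reals^{n_i}\to\reals$, $i\in I$, is {\em
formally free} if for any distinct pairs $(i_1,a_1),\ldots,(i_k,a_k)$,
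with $a_j\in\reals^{n_{i_j}}$, the Taylor series of the $F_{i_j}$ at
the $a_j$ form a free tuple.

For one function of one variable this is the strong transcendence of
Le Gal \cite{LG}. Facts~\ref{omin} and~\ref{exist} below adapt his
arguments, which build on \cite{LGR}; generic smooth functions were
also treated by Grigoriev \cite{G}. We give full proofs, since we need
several variables and uncountable families.

\begin{fact}\label{free}
Let $u$ be free and let $K\sub\reals$ be a finitely generated field.
\begin{enumerate}
\item For all large $N$, the coefficients of $u$ of degree greater
than $N$ are algebraically independent over $K(c_N(u))$.
\item If $b$ is a tuple of the same shape as $u$ with coefficients in
$K$, then $u+b$ is free.
\end{enumerate}
\end{fact}
\pf (1) The sequence $\delta_K(c_m(u))$ is nondecreasing, and bounded
by (\ref{defect}). Once it has become constant, every further
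coefficient raises the transcendence degree by one.

(2) We have $\delta_\rat(c_m(u+b))\leq\delta_K(c_m(u+b))
=\delta_K(c_m(u))$, which is bounded.\qed

\begin{fact}\label{omin}
If $(F_i)_{i\in I}$ is formally free, then the expansion of the real
field by the restrictions of all the $F_i$ to compact boxes is
o-minimal and polynomially bounded.
\end{fact}
\pf For a smooth function $f$, write $f_a$ for the germ at $0$ of
$x\mapsto f(a+x)$. Consider the following operations on smooth germs
at $0$:
\begin{itemize}
\item[(a)] sums and products;
\item[(b)] $(f,g_1,\ldots,g_m)\mapsto
f(g_1-g_1(0),\ldots,g_m-g_m(0))$;
\item[(c)] $f\mapsto\big(f(x',x_n)-f(x',0)\big)/x_n
=\int_0^1\frac{\partial f}{\partial x_n}(x',sx_n)\,ds$;
\item[(d)] $f(x,y)\mapsto$ the germ $y(x)$ with $y(0)=0$ and
$f(x,y(x))=f(0)$, defined when $\frac{\partial f}{\partial y}(0)\neq0$.
\end{itemize}
A {\em term} is an expression built by these operations from real
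polynomials and from variables which stand for germs. Let $\CC$ be the
set of values of terms at tuples of germs of the form $(F_i)_a$. Let
$\CQ(U)$ consist of the smooth $f$ on $U$ such that $f_a\in\CC$ for all
$a\in U$. Every $F_i$ is in $\CQ$, so it is enough to check the
hypotheses of Theorem~\ref{rsw}.

Closure under restriction is clear. The algebra structure, closure
under composition and Clause (1) come from (a), (b) and (d). To obtain
$\partial f/\partial x_i$, apply (c) to $f(x+se_i)$ in the variable $s$
and then substitute $s=0$. In Clause (2), the germs of the quotient at
points of the hyperplane are given by (c), after permuting the
variables. At other points we multiply by a germ $1/(r+x_i)$ with
$r\neq0$. This germ is in $\CC$, by (d) applied to the polynomial
$(r+x_i)(r^{-1}+y)$.

It remains to prove Clause (3). Let $\tau(\varphi)\in\CC$ have zero
Taylor series, where $\tau$ is a term and
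$\varphi=((F_{i_1})_{a_1},\ldots,(F_{i_k})_{a_k})$. By identifying
variables we may assume that the pairs $(i_j,a_j)$ are distinct. Then
the tuple $\widehat\varphi$ of Taylor series is free. Let $K$ be the
field generated by the coefficients of the polynomials occurring in
$\tau$, and let $K_N=K(c_N(\widehat\varphi))$. Let $\Psi_N$ be the set
of all tuples $\psi$ of smooth germs, of the same shape as $\varphi$,
with $c_N(\widehat\psi)=c_N(\widehat\varphi)$. We make two claims, both
proved by induction on the subterms of $\tau$.
\vspace{2mm}

{\em Claim 1. For all large $N$, the term $\tau$ is defined at every
$\psi\in\Psi_N$. Moreover, each Taylor coefficient of $\tau(\psi)$ is
given by a polynomial over $K_N$, independent of $\psi$, in the Taylor
coefficients of $\psi$ of degree greater than $N$.}

If this holds for one $N$ then it holds for all larger $N$. In (a), (b)
and (c), each Taylor coefficient of the result is a polynomial over
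$\rat$ in finitely many Taylor coefficients of the arguments. In (d) we
need in addition the inverse of $\frac{\partial f}{\partial y}(0)$. By
induction this derivative is a polynomial in finitely many coefficients
of $\psi$. For large $N$ it is therefore constant on $\Psi_N$, and
equal to its value at $\varphi$, which is a nonzero element of $K_N$.
\vspace{2mm}

{\em Claim 2. Let $\psi^\nu$ be tuples of polynomials which converge to
$\varphi$, with all derivatives, uniformly near $0$. Then there is an
open ball around $0$ on which, for all large $\nu$, the germs
$\tau(\psi^\nu)$ have analytic representatives, and these converge
uniformly, with all derivatives, to a representative of
$\tau(\varphi)$.}

At each step we may shrink the ball. Case (a) is clear, and (c)
follows from its integral formula. For (b), choose the ball so small
that $g-g(0)$ maps it into a compact subset of the ball obtained for
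$f$. The same then holds for $g^\nu-g^\nu(0)$, with one slightly larger
compact set for all large $\nu$, and the chain rule applies. For (d),
choose a small closed ball $D$ and $\eta>0$ such that
$\partial f/\partial y\neq0$ on $D\times[-\eta,\eta]$, and $f-f(0)$ is
strictly positive on one of $D\times\{\pm\eta\}$ and strictly negative
on the other. For large $\nu$ the same is true of $f^\nu$, with a
common lower bound for $|\partial f^\nu/\partial y|$. So the implicit
functions $y^\nu$ are defined on $D$, are analytic in its interior,
and converge uniformly to $y$. Their derivatives converge by implicit
differentiation.
\vspace{2mm}

Now take $N$ large enough for Claim 1 and Fact~\ref{free}(1). The
polynomials of Claim 1 vanish at the coefficients of $\varphi$ of
degree greater than $N$, and these are algebraically independent over
$K_N$. So the polynomials are zero, and $\tau(\psi)$ has zero Taylor
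series for {\em every} $\psi\in\Psi_N$.

Choose polynomials $\psi^\nu$ as in Claim 2. Adding to $\psi^\nu$ the
Taylor polynomials of order $N$ of $\varphi-\psi^\nu$, which tend to
zero, we may assume that $\psi^\nu\in\Psi_N$. For large $\nu$, the
function $\tau(\psi^\nu)$ is then analytic on a fixed ball and has zero
Taylor series at the center. It vanishes on that ball, and hence so
does the limit $\tau(\varphi)$.\qed

\begin{fact}\label{exist}
There is a formally free family of smooth functions
$G_{n,s}:\reals^n\to\reals$, indexed by all $n\geq1$ and $s\in\reals$.
\end{fact}
\pf It is enough to find a formally free sequence $G=(G_n)_{n\geq1}$ in
the Fr\'echet space $X=\prod_nC^\infty(\reals^n)$. Indeed, put
$G_{n,s}(x)=G_{n+1}(x,s)$. Distinct pairs $((n,s),a)$ give distinct
pairs $(n+1,(a,s))$, and the Taylor coefficients of $G_{n,s}$ at $a$
form a sublist of those of $G_{n+1}$ at $(a,s)$.

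Fix $n_1,\ldots,n_k$ and $m$, and let $e=n_1+\cdots+n_k$. Let
$P\sub\reals^e$ be the open set of all $a=(a_1,\ldots,a_k)$ for which
the pairs $(n_j,a_j)$ are distinct. Let $J(G,a)\in\reals^\ell$ be the
list of the Taylor coefficients of degree at most $m$ of the $G_{n_j}$
at the $a_j$. For each $a\in P$ the linear map
$J(\cdot,a):X\to\reals^\ell$ is onto, as one sees using bump functions.

Let $L\sub P$ be compact, and let $V\sub\reals^\ell$ be an algebraic
set, defined over $\rat$, of dimension less than $\ell-e$. The set
$$\{G\in X:\ J(G,a)\notin V\text{ for all }a\in L\}$$
is open, and we show that it is dense. By compactness there are a
finite dimensional subspace $W\sub X$ and an open set $P'$, with
$L\sub P'\sub P$, such that $J(\cdot,a)$ maps $W$ onto $\reals^\ell$
for all $a\in P'$. Given $G\in X$, the map $(H,a)\mapsto J(G+H,a)$ is a
submersion on $W\times P'$. The preimage of $V$ is therefore a finite
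union of submanifolds of dimension less than $\dim W$. Its projection
to $W$ has measure zero, so there are arbitrarily small $H$ outside
this projection, as required.

Let $L$ run through a countable exhaustion of $P$. There are countably
many choices of $n_1,\ldots,n_k,m,V$ and $L$, so by Baire's theorem
some $G$ lies in all of the resulting open dense sets. A point of
$\reals^\ell$ of transcendence degree less than $\ell-e$ belongs to
some $V$ as above. Hence $\delta_\rat(J(G,a))\leq e$ for all $a\in P$,
and this bound does not depend on $m$.\qed
\vspace{2mm}

Call a smooth function {\em formally finite} if, at each point, its
Taylor coefficients lie in a finitely generated field, which may depend
on the point. By Fact~\ref{free}(2), a formally free family remains
formally free when an arbitrary formally finite function is added to
each member. These functions will play the part of the flat term
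$e^{-\lambda/x}$. The point is that their integrals are arbitrary.

\begin{fact}\label{carrier}
Let $\mu$ be a Borel probability measure on $\reals^d$ whose support is
compact and infinite, and let $h:\reals^n\to\reals$ be smooth. There is
a formally finite smooth function $B:\reals^{n+d}\to\reals$ such that
$\int B(x,t)\,d\mu(t)=h(x)$ for all $x$.
\end{fact}
\pf Let $b$ be an accumulation point of the support. Choose points
$b_j\neq b$ in the support, for $j\geq1$, with
$|b_{j+1}-b|<|b_j-b|/4$. The open balls $U_j$ with center $b_j$ and
radius $\rho_j=|b_j-b|/2$ are pairwise disjoint and have positive
measure. Put
$$\chi_j(t)=C_j\exp\Big(\frac{-1}{\rho_j^2-|t-b_j|^2}\Big)
\quad\text{for }t\in U_j,$$
and $\chi_j=0$ elsewhere, with $C_j$ chosen so that
$\int\chi_j\,d\mu=1$.

Write $\|\cdot\|_j$ for the $C^j$ norm on the ball of radius $j$ around
the origin. Choose positive numbers $\varepsilon_j$ decreasing to $0$
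such that $\|q\|_j\leq\varepsilon_j$ implies
$\|q(x)\chi_j(t)\|_j\leq2^{-j}$, for all smooth $q$. For $j\geq1$
choose a polynomial $q_j$ with
$\|h-q_j\|_{j+1}\leq\varepsilon_{j+1}/2$, and let $q_0=0$. Then
$\|q_j-q_{j-1}\|_j\leq\varepsilon_j$ for $j\geq2$. So the series
$$B(x,t)=\sum_{j\geq1}\big(q_j(x)-q_{j-1}(x)\big)\chi_j(t)$$
converges with all derivatives, uniformly on compact sets. Integrating
term by term, we get $\int B(x,t)\,d\mu(t)=\lim_jq_j(x)=h(x)$.

We may also differentiate term by term, and all derivatives of $\chi_j$
vanish outside $U_j$. If $t$ lies in no $U_j$, the Taylor series of $B$
at $(x,t)$ is therefore zero. If $t\in U_j$, it is the Taylor series of
the $j$-th term. Its coefficients then lie in the field generated by
$\rho_j$, $\chi_j(t)$, the coordinates of $x$, $t$ and $b_j$, and the
coefficients of $q_j-q_{j-1}$.\qed
\vspace{2mm}

The main result is obtained by putting these facts together.

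\begin{theorem}\label{main}
There is a polynomially bounded o-minimal expansion $\CM$ of the real
field with the following property. Let $n,d\geq1$, let $\mu$ be any
Borel probability measure on $\reals^d$ with infinite support, and let
$h:\reals^n\to\reals$ be any smooth function. Then there is a bounded
smooth function $f$ on $[0,1]^n\times\reals^d$, definable in $\CM$,
such that
$$\int f(x,t)\,d\mu(t)=h(x)\qquad\text{for all }x\in[0,1]^n.$$
\end{theorem}
\pf Let $I$ be the set of all quadruples $i=(n,d,\mu,h)$ as in the
statement for which $\mu$ has compact support. It has the cardinality
of the continuum, so there is an injection $s:I\to\reals$. For
$i\in I$, the function
$$g_i(x)=\int G_{n+d,s(i)}(x,t)\,d\mu(t)$$
is smooth, where $G_{n+d,s(i)}$ comes from Fact~\ref{exist}. Let $B_i$
be given by Fact~\ref{carrier} for $\mu$ and $h-g_i$, and put
$$F_i=G_{n+d,s(i)}+B_i.$$
Then $\int F_i(x,t)\,d\mu(t)=h(x)$. Since $s$ is injective, the
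functions $G_{n+d,s(i)}$, $i\in I$, form a formally free family. By
Fact~\ref{free}(2), so do the $F_i$. Let $\CM$ be the expansion of the
real field by the restrictions of the $F_i$ to compact boxes. (Only
the sums $F_i$ are named, and not their two summands.) By
Fact~\ref{omin}, $\CM$ is o-minimal and polynomially bounded.

Now let $\mu$ and $h$ be arbitrary. The map
$\sigma(t)=t/\sqrt{1+|t|^2}$ is a semialgebraic diffeomorphism of
$\reals^d$ onto the open unit ball, so the image measure $\sigma_*\mu$
has compact infinite support. Take $i=(n,d,\sigma_*\mu,h)$ and
$f(x,t)=F_i(x,\sigma(t))$.\qed

\begin{cor}
\begin{enumerate}
\item For every closed set $Z\sub[0,1]^n$ there is a family
$(Y_x)_{x\in[0,1]^n}$ of compact plane sets, definable in the structure
$\CM$ of Theorem~\ref{main}, such that $Y_x$ has area $1$ exactly when
$x\in Z$.
\item There is a one-parameter family of this kind whose area function
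defines $\mathbb Z$ over the real field.
\item The analogue of (*) for a Borel probability measure $\mu$ on
$\reals^d$ holds for all o-minimal expansions of the real field if and
only if $\mu$ has finite support.
\end{enumerate}
\end{cor}
\pf (1) Take a smooth $h$ with zero set $Z$, and let $f$ be given by
Theorem~\ref{main} for Lebesgue measure on $[0,1]$. For $C>\sup|f|$,
the set
$$Y_x=\{(t,y):\ 0\leq t\leq1,\ \ 0\leq y\leq1+f(x,t)/C\}$$
has area $1+h(x)/C$.

(2) Apply (1) to $Z=\{0\}\cup\{1/k:k\geq1\}$.

(3) If the support is finite, the integral is a finite linear
combination of definable functions. Otherwise apply
Theorem~\ref{main} to a smooth $h$ whose zero set is the set used in
(2).\qed
\vspace{2mm}

Thus (*) fails even for smooth integrands on a compact square. Since
the same integrands remain definable in larger structures, it also
fails for the Pfaffian closures of $\CM$ and $\CN$, which are o-minimal
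and define the exponential.
\vspace{3mm}

\noindent{\bf A question } Both constructions depend on the freedom to
choose a function with a given divergent expansion. They do not decide
(*) for $\reals_{\exp}$ or $\Ranexp$, where we have no such freedom.
What remains of the problem may be put as follows:

Is there {\em some} o-minimal expansion of the real field in which the
integral in (*) is definable for every bounded definable $f$?

Such a structure defines the logarithm, and hence the Borel sum $E$.
Among the solutions $E(x/\lambda)+ce^{-\lambda/x}$ of Euler's equation
along our ray, each of which generates an o-minimal structure, it must
therefore define the one with $c=0$ and no other.

\end{document}
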